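\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Ex{\mathbb{E}}
\newcommand\cY{\mathcal{Y}}
\newcommand\Sym{\mathcal{S}}
\DeclareMathOperator{\rank}{rank}
\newcommand\rk{\medskip\noindent{\sc Remark.} }
\newcommand\rks{\medskip\noindent{\sc Remarks.} }

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\begin{document}

\title{Halving the complete design and related lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hartman conjectured that the $k$-subsets of a $v$-set split into two $t$-designs of equal size whenever the obvious parity conditions hold. We prove this when $\binom vk/\binom vt \ge C(\log \binom vk)^9$. Consequently, nontrivial simple $t$-designs with block size $t+1$ exist on $O(t^{11})$ points. For infinitely many $t$, nontrivial simple $t$-designs exist on $(2+o(1))t$ points, which is asymptotically best possible. The proof combines eigenvalues of the Johnson scheme with the reverse Minkowski theorem.
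\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a set of $v$ \emph{points}, and let $1 \le t<k<v$. A \emph{simple $t$-$(v,k,\lambda)$ design} is a nonempty family of distinct $k$-subsets of $X$, called \emph{blocks}, such that every $t$-subset lies in exactly $\lambda$ blocks. The family $\binom Xk$ is the \emph{complete} design, and any other is \emph{nontrivial}.

A \emph{halving} is a partition of $\binom Xk$ into two $t$-designs of equal size. Since blocks may be replaced by their complements, we assume throughout that $k \le v/2$.

\begin{ex}
Take $X=\Z_5\cup\{\infty\}$. The ten triples $\{\infty,i,i+1\}$ and $\{i,i+1,i+3\}$, $i \in \Z_5$, cover every pair twice. So do the other ten triples, and we have a halving with $(t,k,v)=(2,3,6)$.
\end{ex}

A $t$-design is also an $i$-design for each $i\le t$. A halving therefore requires that
\begin{equation}\label{parity}
\binom{v-i}{k-i} \text{ is even for } i=0,1,\dots,t.
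\end{equation}
The \emph{halving conjecture} of Hartman \cite{Hartman} asserts that (\ref{parity}) is sufficient. Our main result confirms it as soon as the $k$-subsets outnumber the $t$-subsets by a polylogarithmic factor. Logarithms are natural.

\begin{thm}\label{main}
There is an absolute constant $C$ such that a halving exists whenever $1 \le t<k\le v/2$, condition $(\ref{parity})$ holds, and
\begin{equation}\label{ratio}
\binom vk \ge C\binom vt \left(\log \binom vk\right)^9.
\end{equation}
\end{thm}

\begin{cor}\label{ranges}
For an absolute constant $C'$, the halving conjecture is true if
\begin{enumerate}
\item[(a)] $v\ge C't^{11}$, with no further condition on $k$; or
\item[(b)] $k-t \ge C'\sqrt{k\log k}$, with no further condition on $v$.
\end{enumerate}
\end{cor}

Let $v(t)$ be the least number of points in a nontrivial simple $t$-design. It is well known that such a design has $v>k+t$, so $v(t)\ge 2t+2$.

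\begin{cor}\label{small}
\begin{enumerate}
\item[(a)] For every $t$, there is a simple $t$-$(v,t+1,\frac{v-t}2)$ design with $v=O(t^{11})$.
\item[(b)] We have $v(t)\le(3+o(1))t$ and $\liminf v(t)/t=2$.
\end{enumerate}
\end{cor}

Ajoodani-Namini \cite{AN98} proved the halving conjecture for $t=2$. Recursive constructions give infinite families for larger $t$; see \cite{AN96} and the survey \cite{KT}. Nontrivial simple designs for all $t$ were first found by Teirlinck \cite{Teirlinck}, with $k=t+1$ and $v>((t+1)!)^{2t+1}$. The work of Keevash \cite{Keevash,Keevash2} gives halvings for $v>v_0(k)$, where the known values of $v_0$ are far from polynomial in $k$; see also \cite{GKLO}.

Closest to the present paper is the theorem of Kuperberg, Lovett and Peled \cite{KLP}, extended to large sets in \cite{LRV}. It gives halvings when $\binom vk \ge 2(cv/t)^{ct}$, for an unspecified constant $c$. Roughly, this asks for $\binom vk$ to exceed a fixed power of $\binom vt$, and so it does not reach block sizes near $t$. By comparison, a first moment estimate suggests that some growing factor is natural in (\ref{ratio}). We do not prove the conjecture in full. For instance, the case $k=t+1$ with $v<t^{10}$ is not covered.

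A related method is that of Dukes \cite{Dukes} for fractional decompositions of dense hypergraphs. He attaches to each $t$-set its `fan' of $k$-sets and works only with linear combinations of fans. The resulting square system lies in the Bose--Mesner algebra of the Johnson scheme. Its eigenvalues and a bound in the maximum norm then control the system when only some of the $k$-sets are available.

We borrow his term `fan', but seek weights $\pm1$ rather than rational weights. The Fourier transform, used as in \cite{KLP}, turns the weights on fans into angles. The obstacle is then a combination of fans which is close to an integer vector without being close to an integer combination of fans. We count such combinations by restricting the fans to a sparse random family of $k$-sets. The outline is given in Sections 2 and 3, and the estimates it needs are proved in Sections 4 and 5.

\section{Fans and linear systems modulo one}

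Put
$$B=\binom Xk,\qquad n=|B|,\qquad d=\binom vt,\qquad \ell=\log n.$$
From here until the end of the proof of Theorem~\ref{main}, and in Sections 4 and 5, we assume (\ref{parity}) and (\ref{ratio}). Taking $C$ large, we may suppose that $n$ is large and $n \ge d\ell^9$. Since $n \ge 2^k$, we have $k+1\le 2\ell$. Asymptotic notation refers to $n\to\infty$, and all implied constants are absolute. The Euclidean norm is $\|\cdot\|$, and $y|_S$ is the restriction of $y \in \R^B$ to $S\subseteq B$.

The \emph{fan} of $T \subseteq X$ is the $(0,1)$ vector in $\R^B$ supported on the $k$-sets containing $T$. Let $W_i$ be the matrix whose rows are the fans of the $i$-sets, and let $V_i$ be its row space. The following facts are standard; see \cite{Delsarte,Wilson82} for (a) and (b), and \cite{GJ,Wilson90} for (c).

\begin{lemma}\label{standard}
\begin{enumerate}
\item[(a)] We have $V_0\subset\dots\subset V_k=\R^B$ and $\dim V_i=\binom vi$. The spaces $E_i=V_i\cap V_{i-1}^\perp$, where $V_{-1}=0$, are pairwise non-isomorphic irreducible modules for the symmetric group $\Sym_X$. Their dimensions are $m_i=\binom vi-\binom v{i-1}$.
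\item[(b)] Let $V'\subseteq\R^{\binom Xi}$ be the row space of the inclusion matrix of $(i-1)$-sets versus $i$-sets. Then $W_i^\top$ maps $V'$ onto $V_{i-1}$ and $V'^\perp$ onto $E_i$. On $V'^\perp$, the matrix $M_i=W_iW_i^\top$ has eigenvalue $\binom{v-2i}{k-i}$.
\item[(c)] Every integer vector in $V_i$ is an integer combination of fans of sets of size at most $i$.
\end{enumerate}
\end{lemma}

Write $V=V_t$. A halving is the same as a vector $x\in\{\pm1\}^B$ orthogonal to $V$.

Let $Q=[-\frac12,\frac12]^B$. If $z\in\Z^B$ and $z+V$ meets $Q$, we call the point of $(z+V)\cap Q$ nearest the origin a \emph{leader}. The set $\cY$ of leaders is finite and contains $0$. Distinct leaders are incongruent modulo $V$.

\begin{prop}\label{criterion}
A halving exists provided that
\begin{equation}\label{leadersum}
\sum_{y\in\cY\setminus\{0\}} e^{-\pi^2\|y\|^2/2}<1.
\end{equation}
\end{prop}

\begin{proof}
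Let $L=V\cap\Z^B$. By (\ref{parity}) and Lemma~\ref{standard}(c), every vector in $L$ has even coordinate sum. So, for $x\in\{\pm1\}^B$, the map $w\mapsto e^{\pi i\langle w,x\rangle}$ is a character of the torus $V/L$. It is trivial exactly when $x\perp V$. For uniformly random $x$, this gives
$$\det L\cdot \Pr(x\perp V)=\int_{V/L}\prod_{K\in B}\cos(\pi w_K)\,dw.$$
Let $f(y)=\prod_K\cos(\pi y_K)$ on $Q$, and $f=0$ elsewhere. The integrand equals $\sum_{z\in\Z^B}(-1)^{\sum_K z_K}f(z+w)$. Collecting the $z$ into cosets of $L$, we obtain
$$\det L\cdot \Pr(x\perp V)=\sum_{y\in\cY}\pm\phi(y),\qquad\text{where } \phi(y)=\int_V f(y+w)\,dw.$$
The term $\phi(0)>0$ has a plus sign. It is now enough to show that $\phi(y)\le e^{-\pi^2\|y\|^2/2}\phi(0)$ for each leader $y$.

Write $f(y)=e^{-\pi^2\|y\|^2/2}g(y)$. The function $g$ is even, and it is log-concave because $\sec^2\ge1$. Suppose $y$ is a leader, $w\in V$ and $y+w\in Q$. By convexity of $Q$ we have $\langle y,w\rangle\ge0$, and so $\|y+w\|^2\ge\|y\|^2+\|w\|^2$. Hence
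$$\phi(y)\le e^{-\pi^2\|y\|^2/2}G(y),\qquad\text{where } G(y)=\int_V e^{-\pi^2\|w\|^2/2}g(y+w)\,dw.$$
Marginals of log-concave functions are log-concave \cite{Prekopa}. Thus $G$ is log-concave and even on $\R^B$, and $G(y)\le G(0)=\phi(0)$.
\end{proof}

\section{Proof of the main theorem}

A subspace of $\R^S$ is \emph{rational} if it is spanned by integer vectors. For rational spaces $Y\subseteq Z$, let $\Gamma(Z,Y)$ be the lattice obtained by projecting $Z\cap\Z^S$ orthogonally onto $Y^\perp$.

Call a lattice \emph{$\alpha$-sparse} if each of its sublattices of rank $r$ has determinant at least $\alpha^r$. In particular, its nonzero vectors have length at least $\alpha$. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite[Theorem 1.2]{RS} states that a $1$-sparse lattice $\Gamma$ of rank $r \ge 1$ satisfies $\sum_{y\in\Gamma}e^{-\pi\tau^2\|y\|^2}\le\frac32$, where $\tau=10(\log r+2)$. We use it in the following form.

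\begin{lemma}\label{rm}
An $\alpha$-sparse lattice of rank at most $n$ has at most $\frac32\exp(O(\ell^2\rho/\alpha^2))$ vectors $y$ with $\|y\|^2\le\rho$.
\end{lemma}

By a \emph{sample of size $s$}, we mean the set of values taken by $s$ independent, uniformly random elements of $B$. The next statement collects what is proved in Sections 4 and 5.

\begin{thm}\label{technical}
There are a rational space $U$, with $V\subseteq U\subseteq\R^B$, and an integer $s=O(n/\ell^4)$ such that the following hold.
\begin{enumerate}
\item[(a)] The lattice $\Gamma(U,V)$ is $\ell^{3/2}$-sparse.
\item[(b)] With probability $1-o(1)$, a sample $S$ of size $s$ satisfies:
\begin{enumerate}
\item[(i)] every $u\in U$ has $\|u\|_\infty\le\|u|_S\|$, and $u$ is integral whenever $u|_S$ is;
\item[(ii)] the lattice $\Gamma_S=\Gamma(\R^S,U|_S)$ is $(1000\sqrt\ell)^{-1}$-sparse.
\end{enumerate}
\end{enumerate}
\end{thm}

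Call $S$ \emph{good} if it satisfies (i) and (ii). We also need a case of the dual Sudakov inequality, with its usual proof \cite[\S3.3]{LT}.

\begin{lemma}\label{net}
Let $S$ be good. The set $\{u\in U:\|u|_S\|^2\le\rho\}$ can be covered by $2\exp(O(\ell\rho))$ balls of radius $1/100$ in the norm $\|\cdot\|_\infty$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure on $U$ for the norm $\|u|_S\|$. By (i), each coordinate has variance at most $1$. So the symmetric set $P=\{u \in U:\|u\|_\infty\le2\sqrt\ell\}$ has $\gamma(P)\ge\frac12$. Suppose $u_1,\dots,u_J$ lie in the given set, at pairwise $\infty$-distance more than $1/100$. With $\kappa=400\sqrt\ell$, the sets $\kappa u_j+P$ are disjoint, and each has measure at least $e^{-\kappa^2\rho/2}\gamma(P)$. Hence $J\le2e^{\kappa^2\rho/2}$. A maximal such collection gives the cover.
\end{proof}

\begin{prop}\label{count}
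\begin{enumerate}
\item[(a)] Every nonzero leader $y$ has $\|y\|^2>\ell$.
\item[(b)] For each $\rho \ge 0$, the number of leaders with $\|y\|^2\le \rho$ is $O(e^{3.1\rho})$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $p=s/n=O(\ell^{-4})$. By Markov's inequality, any fixed $y$ has $\|y|_S\|^2\le4p\|y\|^2$ with probability at least $3/4$.

Suppose $S$ is good and $y\in\Z^B+U$. The projection $\bar y$ of $y|_S$ orthogonal to $U|_S$ lies in $\Gamma_S$. We observe that
\begin{equation}\label{lift}
\text{if } \bar y=0, \text{ then } y=z+u \text{ with } z\in\Z^B,\ u\in U \text{ and } u|_S=y|_S.
\end{equation}
Indeed, choose $u \in U$ with $u|_S=y|_S$, and write $y-u=z'+u'$ with $z' \in \Z^B$ and $u' \in U$. Then $u'$ is integral on $S$, and hence on $B$.

For (a), let $y$ be a leader with $\|y\|^2\le\ell$. There is a good $S$ with $\|y|_S\|^2=O(\ell^{-3})$, and then $\bar y=0$ by (ii). In (\ref{lift}) we have $\|u\|_\infty<\frac12$, so $z=0$ and $y\in U$. Now the projection of $y$ onto $V^\perp$ lies in $\Gamma(U,V)$ and has length at most $\sqrt\ell$. It vanishes by Theorem~\ref{technical}(a), and so $y=0$.

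For (b), let $\cY'$ be a maximal set of leaders with $\|y\|^2\le \rho$ which are pairwise incongruent modulo $U$. By Markov's inequality again, there is a good $S$ for which at least half of $\cY'$ has $\|y|_S\|^2\le4p\rho$. We sort these leaders in two steps.

First, sort them by $\bar y$. By Lemma~\ref{rm}, there are at most $\frac32\exp(O(\ell^3p\rho))$ classes. Within a class, fix one leader $y^0$. By (\ref{lift}), each member $y$ has $y-y^0\in u+\Z^B$ for some $u\in U$ with $\|u|_S\|^2\le16p\rho$. Second, sort the class by a ball from Lemma~\ref{net} which contains $u$. This gives at most $2\exp(O(\ell p\rho))$ subclasses.

Fix a leader $y$ in some subclass. Any other member $y'$ has
$$y-y'=z+u',\qquad z\in\Z^B,\quad u'\in U,\quad \|u'\|_\infty\le0.02,$$
and $z$ determines $y'$. Since $y,y'\in Q$, a coordinate $z_K$ can be nonzero only if $|y_K|\ge0.48$, and it then equals the sign of $y_K$. So the subclass has at most $2^{\rho/0.48^2}\le e^{3.01\rho}$ members. Altogether, $|\cY'|\le6e^{(3.01+o(1))\rho}$.

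Finally, let $y^0\in\cY'$, and consider the leaders $y \in y^0+U$ with $\|y\|^2\le \rho$. The differences $y-y^0$ project to distinct vectors of $\Gamma(U,V)$ of squared length at most $4\rho$. By Lemma~\ref{rm}, there are at most $\frac32e^{O(\rho/\ell)}$ of them.
\end{proof}

Since $\pi^2/2>4.9$, Proposition~\ref{count} bounds the sum in (\ref{leadersum}) by
$$\sum_{j\ge\lfloor\ell\rfloor}O\big(e^{3.1(j+1)}\big)e^{-4.9j}=o(1).$$
Theorem~\ref{main} now follows from Proposition~\ref{criterion}.

\begin{proof}[Proof of Corollary~\ref{ranges}]
We check (\ref{ratio}), noting that $n/d$ increases with $k$. Suppose first that $v\ge C't^{11}$. If $k\le t+20$, then $n/d\ge(v-t)/(t+1)$ and $\ell\le(t+20)\log v$. If $k>t+20$, then $n/d\ge v^{10}$ and $\ell\le v$. Either pair of bounds suffices for large $C'$.

For (b), put $b=k-t$ and $\mu=v/(2k)\ge1$. Then
$$\frac nd\ge\left(\frac{v-t}k\right)^b\ge \mu^b\left(1+\frac bk\right)^b\ge\mu^b\,2^{b^2/k},$$
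while $\ell\le k\log(2e\mu)\le2k\mu$. This suffices when $b\ge C'\sqrt{k\log k}$ and $C'$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{small}]
Suppose $k<2^a$ and $v-k\equiv-1\pmod{2^a}$. For $i<k$, adding $k-i$ to $v-k$ in base two produces a carry. So (\ref{parity}) holds by Kummer's theorem. Take $a$ minimal, so that $2^a\le 2k$.

For (a), let $k=t+1$ and take the least such $v \ge 2k$ exceeding $C't^{11}$. For (b), take $k=t+O(\sqrt{t\log t})$ satisfying Corollary~\ref{ranges}(b), and $v=k+2^a-1$. Then $2k\le v<3k$. If instead we start from $k=2^a-1$ and let $t=k-\lceil C'\sqrt{k\log k}\,\rceil$, then $v=2k=(2+o(1))t$.
\end{proof}

\section{The Johnson scheme and height estimates}

The \emph{height} of a rational space $Y\subseteq\R^S$ is $h(Y)=\log\det(Y\cap\Z^S)$, with $h(0)=0$. It is nonnegative, and only finitely many $Y \subseteq \R^S$ have height below any given bound. We use the classical relations
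\begin{equation}\label{heights}
h(Y^\perp)=h(Y),\qquad h(Y+Z)+h(Y\cap Z)\le h(Y)+h(Z);
\end{equation}
see \cite[Chapter I]{Schmidt}. For $Y\subseteq Z$ we have $\log\det\Gamma(Z,Y)=h(Z)-h(Y)$. Hence $\Gamma(Z,Y)$ is $\alpha$-sparse if and only if
$$h(Z')-h(Y)\ge(\dim Z'-\dim Y)\log\alpha$$
for all rational $Z'$ between $Y$ and $Z$.

For real $\sigma$, define the \emph{cost} $c_\sigma(Y)=h(Y)+\sigma\dim Y$. It satisfies the inequality in (\ref{heights}). So, among the rational spaces between two given ones, those of least cost are closed under sums. There is thus a unique largest one, and it inherits every symmetry of the data. This device goes back to Stuhler \cite{Stuhler}.

We record the effect of deleting a coordinate. Write $S+K$ for $S\cup\{K\}$. Let $Y\subseteq\R^{S+K}$ be rational, where $K\notin S$, and put $Y'=Y|_S$. If $Y$ contains the unit vector $e_K$, then $c_\sigma(Y)=c_\sigma(Y')+\sigma$. Otherwise $Y$ is the graph of a linear functional $\xi$ on $Y'$, and
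\begin{equation}\label{delete}
c_\sigma(Y)=c_\sigma(Y')+\log\iota+\tfrac12\log(1+\|\xi\|^2).
\end{equation}
Here $\iota$ is the index in $Y'\cap\Z^S$ of the sublattice on which $\xi$ is integral. In particular, restriction never increases cost when $\sigma\ge0$.

Hadamard's inequality, applied to the fans, gives
\begin{equation}\label{hadamard}
h(V_i)\le\tfrac12\binom vi\ell.
\end{equation}
A lower bound comes from the eigenvalue in Lemma~\ref{standard}(b), which is the least eigenvalue of $M_i$.

\begin{lemma}\label{gap}
If $1\le i<k$ and $n\ge\binom vi\ell^6$, then $h(V_i)-h(V_{i-1})>\frac32m_i\log\ell$.
\end{lemma}

\begin{proof}
Put $b=k-i$, $g=v-2i$ and $\theta=\binom gb$. By Lemma~\ref{standard}(b) and (c), the lattice $\Gamma(V_i,V_{i-1})$ is the image of $\Gamma(\R^{\binom Xi},V')$ under $W_i^\top$, and this map multiplies lengths by $\sqrt\theta$. The space $V'$ has a basis of $\binom v{i-1}=m_i\,i/(g+1)$ integer vectors of length at most $\sqrt v$. Therefore
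\begin{equation}\label{gapformula}
h(V_i)-h(V_{i-1})=\frac{m_i}2\log\theta-h(V')\ge\frac{m_i}2\left[\log\theta-\frac i{g+1}\log v\right].
\end{equation}
Since $g\ge2b$, we have $\theta\ge2^b$. Also,
$$\ell^6\le\frac n{\binom vi}=\prod_{j=0}^{b-1}\frac{i+g-j}{i+b-j}\le\min\{\theta,\ e^{bg/i}\}.$$
If $v\le\ell^2$, it follows that $\frac ig\log v\le b/3<0.49\log\theta$. The bracket in (\ref{gapformula}) is then at least $0.51\log\theta>3\log\ell$. If $v>\ell^2$, then $\frac ig\log v=o(1)$ because $i\le2\ell$, and the bracket is at least $6\log\ell-1$.
\end{proof}

We now choose $U$. Let $R$ be a sample of size $s_0=\lceil3d\ell\rceil$. Among the rational spaces between $V|_R$ and $\R^R$, let $Y_R$ be the largest one minimizing $c_1$. For a rational space $Z$ with $V\subseteq Z\subseteq\R^B$, put
$$\Phi(Z)=n^2\Pr\big(Z|_R\not\subseteq Y_R\big)-\dim Z.$$
This function takes finitely many values and is invariant under $\Sym_X$. The event for $Z_1+Z_2$ is the union of the events for $Z_1$ and $Z_2$, and the event for $Z_1\cap Z_2$ lies in their intersection. So $\Phi$ also satisfies the inequality in (\ref{heights}). Define $U$ to be its largest minimizer. Then $U$ is invariant under $\Sym_X$, and so it is a sum of some of the $E_i$.

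\begin{lemma}\label{Usize}
We have $\dim U\le\frac32d\ell$ and $h(U)\le3d\ell^3$. If $E_i\subseteq U$, then $\binom vi\le3d\ell^2$.
\end{lemma}

\begin{proof}
From $\Phi(U)\le\Phi(V)$ we get $\Pr(U|_R\not\subseteq Y_R)\le1/n$. Also $\dim Y_R\le c_1(Y_R)\le c_1(V)\le d(1+\ell/2)$. Hence $\bar r=\Ex\dim U|_R$ is at most $d\ell$.

Let $\Pi$ be the orthogonal projection onto $U$, and put $D=\dim U$. By transitivity, $\|\Pi e_K\|^2=D/n$ for all $K$. So an $r$-dimensional subspace of $U$ contains $\Pi e_K$ for at most $rn/D$ elements $K$. Now $\dim U|_R$ is the rank of $\{\Pi e_K:K\in R\}$. Exposing the sample one element at a time, we find $\bar r\ge s_0(1-\bar r/D)$. As $\bar r\le s_0/3$, this gives $D\le\frac32\bar r \le \frac32 d\ell$.

Next, $\binom vi=m_i\big(1+\frac i{v-2i+1}\big)\le2\ell m_i$, which proves the last claim. Finally, (\ref{heights}) and (\ref{hadamard}) give $h(E_i)\le h(V_i)+h(V_{i-1})\le2\ell^2m_i$. Summing over the $E_i\subseteq U$ yields $h(U)\le2\ell^2D$.
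\end{proof}

\begin{proof}[Proof of Theorem~\ref{technical}(a)]
Let $\sigma=-\frac32\log\ell$, and let $Y$ be the largest space of least cost $c_\sigma$ between $V$ and $U$. It suffices to show that $Y=V$. Being invariant, $Y$ is a sum of some of the $E_i$. Suppose the largest index $i$ which occurs exceeds $t$. Then $Y+V_{i-1}=V_i$, and so
$$h(Y)-h(Y\cap V_{i-1})\ge h(V_i)-h(V_{i-1})>\tfrac32m_i\log\ell$$
by Lemmas~\ref{gap} and~\ref{Usize}. Thus $Y\cap V_{i-1}$ is cheaper than $Y$, a contradiction.
\end{proof}

\section{Estimates for the restricted system}

It remains to prove Theorem~\ref{technical}(b). For $S\subseteq B$ and $\sigma\ge1$, let
$$F_\sigma(S)=\min\{c_\sigma(Y): U|_S\subseteq Y\subseteq\R^S,\ Y\text{ rational}\},\qquad \Delta_\sigma(S)=c_\sigma(U|_S)-F_\sigma(S).$$
A space attaining the minimum is \emph{$\sigma$-optimal for $S$}. We call $\Delta_\sigma(S)\ge0$ the \emph{excess}. It measures the failure of $\Gamma_S$ to be $e^{-\sigma}$-sparse.

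\begin{lemma}\label{submodular}
The set function $F_\sigma$ is increasing, submodular and invariant under $\Sym_X$.
\end{lemma}

\begin{proof}
It is invariant because $U$ is, and increasing because restriction does not increase cost. Taking orthogonal complements, $F_\sigma(S)$ is the minimum of $h(N)+\sigma(|S|-\dim N)$ over rational spaces $N\subseteq U^\perp$ supported on $S$. If $N_1,N_2$ attain this for $S_1,S_2$, then $N_1+N_2$ and $N_1\cap N_2$ are candidates for $S_1\cup S_2$ and $S_1\cap S_2$. Now apply (\ref{heights}).
\end{proof}

Put $A=\lceil2\ell\rceil$, and for $0\le a\le A$ let
$$\sigma_a=2+\tfrac12\log(3\ell)+a/\ell.$$
By Lemma~\ref{Usize}, both $F_{\sigma_a}(S)$ and $\Delta_{\sigma_a}(S)$ are at most $c_{\sigma_a}(U)\le4d\ell^3$. Say that $S$ is \emph{settled} if
$$F_{\sigma_a}(S+K)-F_{\sigma_a}(S)\le\frac1{2\ell}\qquad\text{for all } K\in B \text{ and } 0\le a\le A.$$
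By submodularity, supersets of settled sets are settled. The following use of transitivity is borrowed from the theory of codes on erasure channels \cite{KKMPSU}.

\begin{lemma}\label{settle}
A sample of size $A\lceil24d\ell^4\rceil$ is settled with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Fix $K$ and $a$, and write $F=F_{\sigma_a}$. Let $S_j$ be the set of the first $j$ elements drawn. By transitivity,
$$\Ex[F(S_j+K)-F(S_j)]=\Ex[F(S_{j+1})-F(S_j)].$$
These quantities are nonincreasing in $j$, and their sum is at most $4d\ell^3$. So the $j$th is at most $4d\ell^3/j$. For $j=\lceil24d\ell^4\rceil$, the increment at $K$ thus exceeds $1/(2\ell)$ with probability at most $1/3$. For the union of $A$ independent samples of this size, submodularity reduces the probability to $3^{-A}\le n^{-2}$. There are only $n(A+1)$ pairs $(K,a)$.
\end{proof}

On a settled set, each missing coordinate is a short, integral linear function of the known ones.

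\begin{lemma}\label{extend}
Let $S$ be settled, $K\notin S$ and $\sigma=\sigma_a$. There are a rational space $Y_K$, with $U|_S\subseteq Y_K\subseteq\R^S$, and a linear functional $\xi_K$ on $Y_K$ such that:
\begin{enumerate}
\item[(a)] $\|\xi_K\|\le1$, the values of $\xi_K$ on $Y_K\cap\Z^S$ are integers, and $\xi_K(u|_S)=u_K$ for all $u\in U$;
\item[(b)] $Y_K$ contains every space which is $(\sigma+1/\ell)$-optimal for $S$;
\item[(c)] $\Delta_\sigma(S)-\Delta_\sigma(S+K)\ge\beta_K/4$, where $\beta_K$ is the squared norm of $\xi_K$ on $Y_K\cap(U|_S)^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ be $\sigma$-optimal for $S+K$, and put $Y_K=Y|_S$. Then
$$F_\sigma(S)\le c_\sigma(Y_K)\le c_\sigma(Y)\le F_\sigma(S)+\frac1{2\ell}.$$
It follows that $e_K\notin Y$, so $Y$ is the graph of a functional $\xi_K$. In (\ref{delete}) we must have $\iota=1$ and $\|\xi_K\|\le1$. Since $Y\supseteq U|_{S+K}$, this proves (a).

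Let $Z$ be $(\sigma+1/\ell)$-optimal for $S$. Then
$$-\frac1{2\ell}\le c_\sigma(Y_K+Z)-c_\sigma(Y_K)\le c_\sigma(Z)-c_\sigma(Y_K\cap Z)\le-\frac{\dim Z-\dim(Y_K\cap Z)}\ell.$$
Hence $Z\subseteq Y_K$, proving (b).

The squared norm of $\xi_K$ on $U|_S$ is $\|\xi_K\|^2-\beta_K$. Applying (\ref{delete}) to both $Y$ and $U|_{S+K}$, we obtain
$$\Delta_\sigma(S)-\Delta_\sigma(S+K)=c_\sigma(Y_K)-F_\sigma(S)+\frac12\log\frac{1+\|\xi_K\|^2}{1+\|\xi_K\|^2-\beta_K}\ge\frac{\beta_K}4.\qedhere$$
\end{proof}

In particular, the excess can only decrease as a settled set grows. We show next that it decreases quickly, for otherwise $U$ could be enlarged.

We use the matrix Chernoff bound \cite[Theorem 1.1]{Tropp} in the following form. Consider independent random positive semidefinite matrices of order at most $n$. Suppose each has norm at most $1$, and that the expectation of their sum has norm at most $1$. Then, for $\beta\ge e$, the norm of the sum exceeds $\beta$ with probability at most $n(e/\beta)^\beta$.

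\begin{prop}\label{decay}
If $S$ is settled and $0 \le a<A$, then
$$\frac1n\sum_{K\notin S}\big[\Delta_{\sigma_a}(S)-\Delta_{\sigma_a}(S+K)\big]\ge\frac{\Delta_{\sigma_{a+1}}(S)}{2s_0}.$$
\end{prop}

\begin{proof}
Put $\sigma'=\sigma_{a+1}$, and take $\xi_K$ and $\beta_K$ from Lemma~\ref{extend} with $\sigma=\sigma_a$. If the claim fails, then
\begin{equation}\label{slow}
\frac{s_0}{2n}\sum_{K\notin S}\beta_K<\Delta_{\sigma'}(S).
\end{equation}
Let $Z$ be $\sigma'$-optimal for $S$. Each $\xi_K$ is defined on $Z$, so we may extend $z\in Z$ to $\hat z\in\R^B$ by putting $\hat z_K=\xi_K(z)$ for $K\notin S$. This linear map sends integer vectors to integer vectors, and it sends $u|_S$ to $u$ for each $u\in U$.

Let $H=Z\cap(U|_S)^\perp$ and $\Gamma=\Gamma(Z,U|_S)\subseteq H$. For $z\in\Gamma$ we have $\hat z\in\Z^B+U$. By the choice of $Z$,
$$\log\det\Gamma+\sigma'\rank\Gamma=-\Delta_{\sigma'}(S).$$
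Give $H$ the larger quadratic form
$$q(z)=\|z\|^2+\frac{s_0}n\sum_{K\notin S}\xi_K(z)^2,$$
and write $\det_q$ for determinants measured by $q$. Recall that $\log\det(I+N)\le\operatorname{tr}N$ for positive semidefinite $N$. So the change of form raises $\log\det\Gamma$ by at most the left side of (\ref{slow}), and $\log\det_q\Gamma+\sigma'\rank\Gamma<0$.

Choose a sublattice $\Gamma_1\subseteq\Gamma$ minimizing $\log\det_q\Gamma_1+\sigma'\rank\Gamma_1$. Then $\Gamma_1\ne0$. Let $U_1$ be spanned by $U$ and the vectors $\hat z$, $z\in\Gamma_1$. This is a rational space properly containing $U$.

Now draw the sample $R$ of size $s_0$. For $z\in H$ we have $\hat z_K^2\le q(z)$ for all $K \in B$, and $\frac{s_0}n\|\hat z\|^2\le q(z)$. By the Chernoff bound, with probability at least $1-n^{-2}$,
\begin{equation}\label{chernoff}
\|\hat z|_R\|^2\le3\ell\,q(z)\qquad\text{for all } z\in H.
\end{equation}
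Suppose that (\ref{chernoff}) holds and that $U|_R\subseteq Y_R$. We claim that $U_1|_R\subseteq Y_R$.

Let $\psi(z)$ be the projection of $\hat z|_R$ orthogonal to $Y_R$. Then $\psi(\Gamma_1)$ is a sublattice of $\Gamma(\R^R,Y_R)$, say of rank $r$. Put $\Gamma_2=\Gamma_1\cap\ker\psi$, so that $\rank\Gamma_1-\rank\Gamma_2=r$. By (\ref{chernoff}) and the minimality of $\Gamma_1$,
$$\log\det\psi(\Gamma_1)\le\log{\det}_q\Gamma_1-\log{\det}_q\Gamma_2+\frac r2\log(3\ell)\le r\left(\tfrac12\log(3\ell)-\sigma'\right)\le-2r.$$
Hence $c_1(Y_R+U_1|_R)\le c_1(Y_R)-r$. Since $Y_R$ has least cost, $r=0$, and the claim follows.

We have shown that $\Pr(U_1|_R\not\subseteq Y_R)\le\Pr(U|_R\not\subseteq Y_R)+n^{-2}$. As $\dim U_1\ge\dim U+1$, this gives $\Phi(U_1)\le\Phi(U)$. But $U$ is the largest minimizer of $\Phi$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{technical}(b)]
Draw a sample $S^0$ as in Lemma~\ref{settle}, and condition on an outcome which is settled. For $0 \le a<A$, obtain $S^{a+1}$ from $S^a$ by drawing $6s_0$ further elements. Then $S=S^A$ is a sample of size $s=O(d\ell^5)=O(n/\ell^4)$. It is settled, so (i) follows from Lemma~\ref{extend}(a).

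Apply Proposition~\ref{decay} to each draw between $S^a$ and $S^{a+1}$. The excesses are nonnegative and nonincreasing along the way, so
$$\Ex\,\Delta_{\sigma_a}(S^a)\ge\frac{6s_0}{2s_0}\,\Ex\,\Delta_{\sigma_{a+1}}(S^{a+1}).$$
Therefore $\Ex\,\Delta_{\sigma_A}(S)\le3^{-A}\cdot4d\ell^3\le1/n$, and $\Delta_{\sigma_A}(S)<1$ with probability $1-o(1)$. In that case, every rational $Y \subseteq \R^S$ containing $U|_S$ with codimension $r\ge1$ has
$$h(Y)-h(U|_S)\ge-\sigma_Ar-1\ge-(\sigma_A+1)r.$$
Since $e^{\sigma_A+1}\le e^6\sqrt{3\ell}<1000\sqrt\ell$, this proves (ii).
\end{proof}

\rks
We have not tried to optimize the exponent in (\ref{ratio}), and the proof gives no efficient way to find a halving. The density $\frac12$ is used in Proposition~\ref{criterion}, where it makes the integrand real. Proposition~\ref{count} makes no use of it or of (\ref{parity}), and so may also be of use for other values of $\lambda$.

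\end{document}
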